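\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Enveloping algebras of solvable Lie algebras]{A short solution of the isomorphism problem for universal enveloping algebras of solvable Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Vilca Rodr\'\i guez, Schneider and Usefi proved that, in characteristic zero, a solvable Lie algebra of dimension at most four is determined by its universal enveloping algebra. We give a short proof that rests on the Poincar\'e--Birkhoff--Witt Theorem and Lie's Theorem. It needs neither the classification of these Lie algebras nor the Frobenius semiradical. A separate final argument removes the bound on the dimension.
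\end{abstract}


\maketitle

\section{Introduction}\label{sec:intro}

The isomorphism problem for universal enveloping algebras is the question of whether a Lie algebra $L$ can be recovered from the associative algebra $U(L)$. There are finite-dimensional counterexamples in prime characteristic \cite{RU,SU,Topley}. In characteristic zero, the answer is positive in dimension three, by the work of Malcolmson~\cite{Malcolmson} and of Chun, Kajiwara and Lee~\cite{CKL}, and for nilpotent Lie algebras, by a theorem of Campos, Petersen, Robert-Nicoud and Wierstra~\cite{CPRW}. See~\cite{survey} for a survey.

Solvable Lie algebras of dimension four were treated by Vilca Rodr\'\i guez, Schneider and Usefi~\cite{RSU}. Their proof, the only one that we know, starts from de Graaf's classification~\cite{deGraaf} and arranges its fourteen families in six groups. The algebras are then separated by the invariants of~\cite{RU}, by the theory of the Frobenius semiradical, and by further invariants constructed for the purpose. The smaller dimensions are quoted from~\cite{CKL}.

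We replace these tools with one observation. If $U(L)=U(H)$ and $y\in H$, then $\ad y$ is locally finite on $U(L)$, and very few elements of $U(L)$ have this property. In Section~\ref{sec:finite}, this leads to the following result.

\begin{theorem}\label{th:quotient}
Let $L$ and $H$ be finite-dimensional solvable Lie algebras over a field of characteristic zero, with nilradicals $M$ and $N$. If $U(L)\cong U(H)$, then $\dim L=\dim H$ and there is an isomorphism $L/M'\to H/N'$ that maps $M/M'$ onto $N/N'$.
\end{theorem}

In dimension at most four, nothing is lost by factoring out $M'$. We check this in Section~\ref{sec:four}, and so obtain the main theorem of~\cite{RSU}.

\begin{theorem}[{\cite[Theorem 1.3]{RSU}}]\label{th:four}
Over a field of characteristic zero, two solvable Lie algebras $L$ and $H$ of dimension at most $4$ that satisfy $U(L)\cong U(H)$ are isomorphic.
\end{theorem}

The proof of Theorem~\ref{th:four} is complete at the end of Section~\ref{sec:four}. Section~\ref{sec:all} is a supplement, in which Section~\ref{sec:finite} is combined with an approximation argument to prove a stronger statement that appears to be new.

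\begin{theorem}\label{th:all}
Theorem~\ref{th:four} holds for solvable Lie algebras of any finite dimension.
\end{theorem}

Several ideas are borrowed. The closest predecessor of Theorem~\ref{th:quotient} is \cite[Theorem 1.1]{RSU}, modelled on Whitcomb's theorem for group rings. It gives $L/M'\cong H/N'$ for ideals $M$ and $N$ of codimension one, under the hypothesis that the isomorphism takes $MU(L)$ to $NU(H)$. The normalization of the augmentation comes from \cite[Lemma 2.1]{RU}. Studying elements through the local finiteness of their adjoint action goes back to Dixmier~\cite{Weyl}. Claim~1 below adapts the familiar fact that a locally finite derivation of a polynomial ring that preserves a principal ideal rescales its generator. The strategy of Section~\ref{sec:all}, successive corrections obtained from a Poincar\'e--Birkhoff--Witt retraction, is that of \cite[Sections 1 and 2]{CPRW}; we carry it out inside $U(L)$, without Koszul duality.

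\section{Preliminaries}\label{sec:prelim}

Unless stated otherwise, Lie algebras are finite-dimensional over a field $\F$ of characteristic zero. We write $\gamma_i(L)$ for the lower central series of $L$, so that $\gamma_1(L)=L$ and $\gamma_2(L)=L'$. A linear operator is \emph{locally finite} if every vector lies in a finite-dimensional invariant subspace, and \emph{locally nilpotent} if every vector is killed by some power of it.

We use the following textbook facts; see \cite[Chapter 2]{Dixmier} and \cite[Chapter I, \S\S4--5]{Bourbaki}. By the Poincar\'e--Birkhoff--Witt (PBW) Theorem, the ordered monomials in a basis of $L$ form a basis of $U(L)$, and $U(L)$ is a domain whose units are scalars. If $I$ is an ideal of $L$, then $IU(L)$ is the kernel of the surjection $U(L)\to U(L/I)$. If $\lambda\in L^*$ vanishes on $L'$, then $x\mapsto x+\lambda(x)$ extends to an automorphism $\tau_\lambda$ of $U(L)$. If $L$ is solvable, then, by Lie's Theorem, its nilradical contains $L'$ and consists of the $x\in L$ for which $\ad x$ is nilpotent. Taking the nilradical commutes with extension of the field.

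From now on, $L$ is solvable with nilradical $M$. Put
\[
J=MU(L),\qquad J^0=U(L),\qquad L_0=L,\qquad L_i=\gamma_i(M)\quad(i\geq 1).
\]
Then $[L_i,L_j]\subseteq L_{i+j}$ and $L_i\subseteq J^i$. Fix an ordered basis of $L$ that contains a basis of each $L_i$. The \emph{height} of a basis element is the largest $i$ such that it lies in $L_i$. A \emph{word} is a product of basis elements, and its height is the sum of the heights of its letters. The next two lemmas are standard.

\begin{lemma}\label{lem:height}
The ordered monomials of height at least $i$ form a basis of $J^i$. In particular, $L\cap J^i=L_i$.
\end{lemma}

\begin{proof}
These monomials are linearly independent and lie in $J^i$. Conversely, $J^i$ is spanned by words with at least $i$ letters from $M$. Reordering a word by the rule $xy=yx+[x,y]$ never produces a word of smaller height.
\end{proof}

\begin{lemma}\label{lem:nil}
If $x\in L$ acts nilpotently on $M/M'$, then $x\in M$.
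\end{lemma}

\begin{proof}
For $i\geq 1$, the $L$-module $L_i/L_{i+1}$ is a quotient of $(M/M')^{\otimes i}$, so $x$ acts nilpotently on it. Since $[x,L]\subseteq M$, the operator $\ad x$ is nilpotent.
\end{proof}

\section{Locally finite elements of universal enveloping algebras}\label{sec:finite}

The following proposition is the main step.

\begin{proposition}\label{prop:key}
Let $K=L/M'$ and $V=M/M'$, and let $u\in U(K)$. If $\ad u$ is locally finite on $U(K)$, then $u\in K+U(V)$. If it is locally nilpotent, then $u\in U(V)$.
\end{proposition}

\begin{proof}
Extending the field affects neither the hypotheses nor the conclusions, so we assume that $\F$ is algebraically closed. Set $B=U(K)$ and $D=\ad u$; in both cases $D$ is locally finite. Call $\lambda\in K^*$ a \emph{weight} if there is a non-zero $e\in V$ such that $[x,e]=\lambda(x)e$ for all $x\in K$. Weights vanish on the abelian ideal $V$, which contains $K'$.

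\medskip
\noindent\emph{Claim 1.} If $\lambda$ is a weight, then $\tau_\lambda(u)-u$ is a scalar. This scalar is zero if $D$ is locally nilpotent.

\medskip
\noindent\emph{The proof of Claim 1.}
With $e$ as above, $xe=e(x+\lambda(x))$ for $x\in K$, and so $be=e\tau_\lambda(b)$ for all $b\in B$. Thus $eB$ is a two-sided ideal, hence $D$-invariant, and
\[
D(e)=e(\tau_\lambda(u)-u).
\]
It therefore suffices to show that $e$ is an eigenvector of $D$.

Let $R=\F[[t]]$. If $W$ is a finite-dimensional $D$-invariant subspace of $B$, then $\exp(\pm tD)$ maps $W$ into $W\otimes R$. Hence $\varphi=\exp(tD)$ is an automorphism of the algebra $B\otimes R$, and
\[
\varphi(e)=ec,\qquad \varphi^{-1}(e)=ec'\qquad\text{for some } c,c'\in B\otimes R.
\]
This gives $e=\varphi(ec')=ec\varphi(c')$. Now $B\otimes R$ is a subring of the enveloping algebra of $K\otimes\F((t))$ over $\F((t))$, a domain whose units are scalars. So $c\varphi(c')=1$ and $c\in R$. Comparing the coefficients of $t$ in $\varphi(e)=ec$ gives $D(e)\in\F e$, which proves the claim.

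\medskip
Since $K$ acts on $V$ by commuting operators, every eigenvalue of $x\in K$ on $V$ equals $\lambda(x)$ for some weight $\lambda$. By Lemma~\ref{lem:nil}, the common kernel of the weights is therefore $V$. Choose weights $\lambda_1,\dots,\lambda_r$ that form a basis of $(K/V)^*$, and $x_1,\dots,x_r\in K$ with $\lambda_i(x_j)=\delta_{ij}$. Let $a_i$ be the scalar $\tau_{\lambda_i}(u)-u$. Then
\[
v=u-a_1x_1-\dots-a_rx_r
\]
is fixed by every $\tau_{\lambda_i}$. By the PBW Theorem, $v$ is uniquely a combination of the monomials $x_1^{k_1}\cdots x_r^{k_r}$ with left coefficients in $U(V)$, and $\tau_{\lambda_i}$ acts on this expression by the substitution $x_i\mapsto x_i+1$. In characteristic zero, a polynomial that is invariant under this substitution does not involve $x_i$. Thus $v\in U(V)$. If $D$ is locally nilpotent, then every $a_i$ is zero and $u=v$.
\end{proof}

\begin{proof}[The proof of Theorem~\ref{th:quotient}]
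Identify $U(H)$ with $A=U(L)$, and let $\varepsilon:A\to\F$ be the algebra homomorphism that vanishes on $L$. Replacing $H$ by its image under the automorphism $\tau_{-\varepsilon|_H}$ of $U(H)$, we may assume that $\varepsilon$ also vanishes on $H$. The roles of $L$ and $H$ are now symmetric. Put $H_0=H$ and $H_i=\gamma_i(N)$ for $i\geq1$.

Let $y\in H$. The derivation $\ad y$ is locally finite on $A$, because it preserves the span of the products of at most $k$ elements of $H$, for each $k$. If $y\in N$, then $\ad y$ is nilpotent on $H$, and so it is locally nilpotent on $A$. Both properties pass to $A/M'A=U(L/M')$. By Proposition~\ref{prop:key},
\[
y\in L+U(M)+M'A\subseteq \F+L+J^2,
\]
and $L$ may be replaced by $M$ here if $y\in N$. As $\varepsilon(y)=0$, we get $H\subseteq L+J^2$ and $N\subseteq M+J^2$. In particular $NA\subseteq J$. By symmetry, $NA=J$ and
\begin{equation}\label{eq:layers}
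L_i+J^{i+1}=H_i+J^{i+1}
\end{equation}
for $i=0,1$. Then \eqref{eq:layers} holds for all $i$ by induction, since for $i\geq 1$ we have $L_{i+1}+J^{i+2}=[L_1+J^2,L_i+J^{i+1}]+J^{i+2}$, and likewise for $H$.

Lemma~\ref{lem:height}, applied to $L$ and to $H$, now gives isomorphisms of Lie algebras
\[
L/M'\cong (L+J^2)/J^2=(H+J^2)/J^2\cong H/N',
\]
under which $M/M'$ corresponds to $N/N'$. It also identifies $L_i/L_{i+1}$ and $H_i/H_{i+1}$ with the same subspace of $J^i/J^{i+1}$ for each $i$, and so $\dim L=\dim H$.
\end{proof}

\section{The proof of Theorem~\ref{th:four}}\label{sec:four}

Let $\dim L\leq 4$. By Theorem~\ref{th:quotient}, it suffices to recover $L$ from $\dim L$ and the pair $(L/M',M/M')$. These data determine $\dim M'$ and $\dim L/M$. If $M'=0$, there is nothing to prove, so let $M'\neq0$. Then $\dim M/M'\geq 2$, for otherwise $M'=[M,M']$, contrary to nilpotency.

Suppose first that $M\neq L$. Then $\dim M=3$, and $L$ has a basis $x,p,q,z$ in which $p,q,z$ span $M$ and $z=[p,q]$ is central in $M$. Write
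\[
[x,p]=ap+bq+sz,\qquad [x,q]=cp+dq+tz.
\]
Replacing $x$ by $x+sq-tp$ makes $s=t=0$ and leaves $a,b,c,d$ unchanged. The Jacobi identity gives $[x,z]=(a+d)z$. So the multiplication table of $L$ is determined by the matrix of $x$ on $M/M'$, which is read off from $L/M'$.

Suppose now that $M=L$, so that $\dim L'$ is $1$ or $2$. We check that $\dim L$ and $\dim L'$ determine $L$. If $\dim L'=1$, then $L'$ is central and the bracket is a non-zero alternating form on $L/L'$. This form has rank two, as $\dim L/L'\leq3$. Hence $L$ is the direct sum of the three-dimensional Heisenberg algebra and an abelian algebra. If $\dim L'=2$, let $p,q$ span a complement to $L'$. Then $z=[p,q]$ spans $L'/\gamma_3(L)$, and $\gamma_3(L)$ is one-dimensional, central, and spanned by $[p,z]$ and $[q,z]$. After a linear change of $p$ and $q$, we have $[q,z]=0$. Thus $L$ has a basis $p,q,z,w$ whose only non-zero brackets are $[p,q]=z$ and $[p,z]=w$. This proves Theorem~\ref{th:four}.\hfill$\Box$

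\section{Solvable Lie algebras of arbitrary dimension}\label{sec:all}

In this section we prove Theorem~\ref{th:all}. Let $W=W_0\supseteq\dots\supseteq W_m=0$ be a filtered vector space, with $W_i=0$ for $i>m$. We write $O(n)$ for a linear map that sends each $W_i$ into $W_{i+n}$, or for a bilinear map that sends each $W_i\times W_j$ into $W_{i+j+n}$. The same notation is used for maps between two filtered spaces. For a bilinear map $\beta:W\times W\to W$ and linear operators $D$ and $g$ on $W$, with $g$ invertible, put
\begin{align*}
\beta^g(a,b)&=g^{-1}\beta(ga,gb),\\
(D\cdot\beta)(a,b)&=\beta(Da,b)+\beta(a,Db)-D\beta(a,b).
\end{align*}

\begin{lemma}\label{lem:exp}
Let $D=O(1)$ and $g=\exp D$. If one of $\beta^g-\beta$ and $D\cdot\beta$ is $O(n)$, then so is the other, and their difference is $O(n+1)$.
\end{lemma}

\begin{proof}
The operator $\partial:\beta\mapsto D\cdot\beta$ is a sum of three commuting nilpotent operators, and exponentiating each gives $\beta^g=(\exp\partial)\beta$. Hence $\beta^g-\beta=E\partial\beta$, where $E=1+\partial/2!+\partial^2/3!+\cdots$. Both $E$ and $E^{-1}$ are polynomials in $\partial$ with constant term $1$, and $\partial$ takes $O(k)$ to $O(k+1)$.
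\end{proof}

\begin{proof}[The proof of Theorem~\ref{th:all}]
Keep the notation of the proof of Theorem~\ref{th:quotient}. Choose $m\geq1$ with $L_m=H_m=0$, and filter $\overline A=A/J^m$ by the images of the $J^i$. By Lemma~\ref{lem:height}, $L$ and $H$ embed in $\overline A$, with induced filtrations $(L_i)$ and $(H_i)$. Let $\mu$ be the commutator bracket of $\overline A$, and let $\mu_L$ be the bracket of $L$.

The symmetrization map $S(L)\to U(L)$ is an isomorphism of $L$-modules for the adjoint actions \cite[2.4.10]{Dixmier}. Projection onto $S^1(L)$ therefore gives a linear map $\pi:A\to L$ with
\begin{equation}\label{eq:pi}
\pi(x)=x,\qquad \pi([x,a])=[x,\pi(a)]\qquad(x\in L,\ a\in A).
\end{equation}
A word of height at least $i$ differs from its symmetrization by a combination of shorter words of height at least $i$. By induction on length, $\pi(J^i)\subseteq L_i$. So $\pi$ induces a filtration-preserving map $\overline A\to L$.

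Call a linear map $f:L\to H$ \emph{admissible} if $f(x)-x\in J^{i+1}$ for all $i$ and all $x\in L_i$. By \eqref{eq:layers}, we can define such a map on our basis of $L$. An admissible map induces isomorphisms $L_i/L_{i+1}\to H_i/H_{i+1}$, so it is bijective and $f(L_i)=H_i$. Its \emph{defect}
\[
\delta_f(x,y)=f^{-1}[f(x),f(y)]-[x,y]
\]
is $O(1)$, because $[f(x),f(y)]-f([x,y])\in H\cap J^{i+j+1}$ for $x\in L_i$ and $y\in L_j$. A defect that is $O(m)$ is zero, and then $f$ is an isomorphism of Lie algebras. It thus suffices to prove the following claim.

\medskip
\noindent\emph{Claim 2.} If $f$ is admissible and $\delta_f=O(n)$ with $n\geq1$, then some admissible map has defect $O(n+1)$.

\medskip
\noindent\emph{The proof of Claim 2.}
Define a linear map $\Phi:A\to A$ by sending each ordered monomial $z_1\cdots z_k$ to $f(z_1)\cdots f(z_k)$. For every word $z_1\cdots z_k$ of height $h$, ordered or not,
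\begin{equation}\label{eq:word}
\Phi(z_1\cdots z_k)\equiv f(z_1)\cdots f(z_k)\pmod{J^{h+n}}.
\end{equation}
This follows by induction on $k$ and, for fixed $k$, on the number of inversions. Indeed, for adjacent letters $x,y$ in the wrong order, compare
\begin{align*}
xy&=yx+[x,y],\\
f(x)f(y)&=f(y)f(x)+f([x,y])+f(\delta_f(x,y)).
\end{align*}
The induction hypothesis matches the contributions of the first two terms on the right, and the last term contributes an element of $J^{h+n}$.

Since $f$ is admissible, $\Phi$ induces an operator on $\overline A$ with $\Phi-1=O(1)$. Hence $D=\log\Phi$ is defined on $\overline A$ and is $O(1)$. By \eqref{eq:word}, the bilinear map $(a,b)\mapsto\Phi(ab)-\Phi(a)\Phi(b)$ is $O(n)$, and so $\mu^\Phi-\mu=O(n)$. As $\Phi|_L=f$, the restriction of $\mu^\Phi-\mu$ to $L\times L$ is $\delta_f$. Lemma~\ref{lem:exp} gives
\[
(D\cdot\mu)|_{L\times L}=\delta_f+O(n+1).
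\]
Apply $\pi$ and put $d=\pi D|_L$. Then $d=O(1)$ and, by \eqref{eq:pi},
\[
d\cdot\mu_L=\delta_f+O(n+1).
\]
Let $g=\exp(-d)$. By Lemma~\ref{lem:exp}, $\mu_L^g=\mu_L-\delta_f+O(n+1)$. Since $g-1=O(1)$, we also have $\delta_f^g=\delta_f+O(n+1)$, and $fg$ is admissible. Its defect is
\[
\delta_{fg}=(\mu_L+\delta_f)^g-\mu_L=O(n+1).\qedhere
\]
\end{proof}

We close by noting that Theorem~\ref{th:four} fails over every field of characteristic $p>0$. The example is an instance of a construction of Topley \cite[Proposition 2]{Topley}. Displaying only non-zero brackets, let
\[
K=\langle e_1,e_2,x\mid [x,e_1]=e_1,\ [x,e_2]=e_1+e_2\rangle.
\]
Let $L=K\oplus\langle z\rangle$, and let $H=K\rtimes\langle y\rangle$ with $[y,e_i]=e_i$ and $[y,x]=0$. Then $y$ acts on $K$ as $(\ad x)^p=\ad(x^p)$. Hence $y\mapsto z+x^p$ and $z\mapsto y-x^p$, together with the identity on $K$, define mutually inverse isomorphisms between $U(H)$ and $U(L)$. However, $Z(L)\neq0$ and $Z(H)=0$. In particular, Conjecture~6.2(1) in the March 2019 version of~\cite{RSU} is false.

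\end{document}
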